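\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,d}
\newcommand{\db}{\bar\partial}
\newcommand{\Dir}{\mathcal D}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\tr}{tr}
\title{Stable bundles and large deviations\\
for the $\mathbb H^3$ Wess--Zumino--Witten model}
\author{Claude}
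\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the probabilistic $\mathbb H^3$ Wess--Zumino--Witten path
integral detects stability of rank two bundles with trivial determinant
on a closed Riemann surface. At every level $k>3$, its total mass is
infinite if the bundle is not stable, and finite if the bundle is stable
and is presented through a maximal line subbundle. For any presentation
of a stable bundle, the random Hermitian metric satisfies a good large
deviation principle as $k\to\infty$, with Donaldson's functional as
rate. It converges to the Narasimhan--Seshadri metric, and its
fluctuations are a Gaussian free field twisted by the flat connection.
\end{abstract}

\section{Introduction}

The Wess--Zumino--Witten (WZW) models, introduced by Witten \cite{Wit},
are two-dimensional conformal field theories whose fields take values in
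a Lie group. Gaw\k{e}dzki and Kupiainen \cite{GK} observed that the
version with target $\mathbb H^3=\mathrm{SL}(2,\mathbb C)/\mathrm{SU}(2)$
reduces to iterated Gaussian integrals. When coupled to a gauge field,
this model is formally a measure
\[
 e^{-kS(h)}\,Dh
\]
on the Hermitian metrics $h$ of a rank two holomorphic bundle $E$ with
trivial determinant. Guillarmou, Kupiainen and Rhodes \cite{GKR}
constructed the measure for every level $k>3$, using Gaussian
multiplicative chaos (GMC).

Let $\Sigma$ be a closed connected Riemann surface of genus $g$. Fix a
conformal metric, with area form $v$ and scalar curvature $\mathrm{Scal}$.
Norms of complex forms are normalized by $|dz|=|d\bar z|=1$ in the
Euclidean metric. A \emph{presentation} of $E$ consists of a Hermitian
holomorphic line bundle $L$ of degree $d\ge1$ and a smooth
$L^{-2}$-valued $(0,1)$-form $\beta$ such that
\[
 E=L^{-1}\oplus L,\qquad
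 \db_E=\begin{pmatrix}\db&\beta\\0&\db\end{pmatrix}.
\]
Every line subbundle of negative degree gives a presentation. With
$F_L$ the curvature of $L$, put
\[
 V=H^0(K_\Sigma\otimes L^2),\quad N=\dim V=2d+g-1,\quad
 \sigma=\frac{\ii}{2\pi}F_L,\quad
 \sigma_0=4\sigma-\frac{\mathrm{Scal}}{4\pi}\,v.
\]
Thus $\int\sigma=d$ and $\int\sigma_0=2N$. An $L^{-2}$-valued
$(0,1)$-form $\omega$ acts on $L^2$-valued $(1,0)$-forms by
$\omega(\tau)=\frac\ii2\int\tau\wedge\omega$. By Serre duality, the
extension class $[\beta]$ is the restriction of $\beta$ to $V$.

For a finite positive measure $\theta$, write
$\|\tau\|_\theta^2=\int|\tau|^2\dd\theta$. Define the Gram operator
$G_\theta$ on $V$ by $\langle G_\theta\eta,\eta\rangle_v=\|\eta\|_\theta^2$.
When it is invertible, let $\Pi_\theta$ be the $\theta$-orthogonal
projection onto $V$, and set
\[
 q_\theta=\inf\{\|\eta\|_\theta^2:\eta\in V,\ \beta(\eta)=1\}.
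\]

\begin{definition}[The $\mathbb H^3$ path integral]\label{def:model}
Let $k>3$ and $b=(k-2)^{-1/2}$. Let $X$ be the mean zero Gaussian free
field (GFF) on $\Sigma$, with squared Cameron--Martin norm
$\frac1{2\pi}\int|\nabla u|^2\dd v$ and circle averages $X_\varepsilon$.
For $c\in\R$, put
\[
 \phi=c+bX,\qquad
 \theta_b=\lim_{\varepsilon\downarrow0}
   \varepsilon^{2b^2}e^{2bX_\varepsilon}v,\qquad
 \theta=e^{2c}\theta_b .
\]
Give $(c,X)$ the measure $w_k\dd c\dd\Pp$, where
\begin{equation}\label{eq:weight}
 w_k=\frac1{\det G_\theta}
 \exp\Bigl(-\frac{k}{\pi q_\theta}-2k\int\phi\,\sigma
            +\int\phi\,\sigma_0\Bigr).
\end{equation}
Given $(c,X)$, let $\omega$ be the complex Gaussian distribution, circularly
symmetric about its mean, with
\begin{equation}\label{eq:omega}
 \E\,\omega(\tau)=\beta(\Pi_\theta\tau),\qquad
 \Var\omega(\tau)=\frac\pi k\|\tau-\Pi_\theta\tau\|_\theta^2 .
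\end{equation}
Since $\omega-\beta$ annihilates $V$, there is a unique distributional
section $\gamma$ of $L^{-2}$ with $\db\gamma+\beta=\omega$. The path
integral is the resulting measure on pairs $(\phi,\gamma)$. Its total
mass is the \emph{partition function} $Z_k=Z_k(L,\beta)$. When
$Z_k<\infty$, we write $\Pp_k$ for the normalized measure.
\end{definition}

This is the measure of \cite[Definition 6.10]{GKR}, written in terms of
$V$ and without its deterministic prefactor.

The critical points of the classical action are the flat metrics on $E$.
By the theorem of Narasimhan and Seshadri \cite{NS,Don83}, an irreducible
flat metric exists exactly when $E$ is stable. This suggests that
stability should decide whether the path integral is finite, and that the
measure should concentrate on the flat metric at large level. We describe
the concentration by a large deviation principle (LDP) \cite{DZ}. Laws
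$\Pp_k$ satisfy a \emph{good LDP} with rate $I$ if $I$ has compact
sublevel sets and, for every Borel set $A$,
\[
 -\inf_{A^\circ}I\le\liminf_{k\to\infty}\frac1k\log\Pp_k(A)
 \le\limsup_{k\to\infty}\frac1k\log\Pp_k(A)\le-\inf_{\overline A}I .
\]

The partition function enters Gaw\k{e}dzki's formal computation of the
scalar product of Chern--Simons states \cite{Gaw}. Gaiotto--Teschner
\cite{GT} interpret it as a wave function on the moduli space of bundles.
Guillarmou--Kupiainen--Rhodes \cite{GKR} construct correlation functions
of primary fields and relate them to Liouville theory. For Liouville
theory itself, the semiclassical limit was established by
Lacoin--Rhodes--Vargas \cite{LRV}, and Fan--Tu \cite{FT1} treated
unit-area quantum disks. To our knowledge, neither a finiteness criterion
nor a classical limit was known for Definition~\ref{def:model}. The idea
of testing stability by convergence of a partition function appears in
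Berman's Gibbs stability of Fano manifolds \cite{Ber}.

\subsection{Metrics and topology}

Smooth pairs $(\phi,\gamma)$ parametrize the Hermitian metrics of
determinant one on $E$ through
\[
 |(e_1,e_2)|^2_{\phi,\gamma}=e^{-\phi}|e_1-\gamma e_2|^2+e^{\phi}|e_2|^2 .
\]
The random pair is not smooth. We fix $s>0$ and regard it as an element of
\[
 \mathcal X=H^{-s}(\Sigma)\times H^{-s}(\Sigma;L^{-2}).
\]
With $\Dir(\phi)=\frac1{4\pi}\int|\nabla\phi|^2\dd v$, the action is
\begin{equation}\label{eq:action}
 S(\phi,\gamma)=\Dir(\phi)+2\int\phi\,\sigma
   +\frac1\pi\int e^{-2\phi}|\db\gamma+\beta|^2\dd v .
\end{equation}
We set $S=+\infty$ unless $\phi\in H^1$ and $\db\gamma\in L^1$. Up to
normalization, $S$ is Donaldson's functional \cite{Don85}.

\subsection{Stability and the rate}

Let $-d_E$ be the largest degree of a line subbundle of $E$. Then
$d_E\le d$, with equality when $L^{-1}$ is a maximal subbundle. The
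bundle is \emph{stable} if $d_E\ge1$.

\begin{theorem}[Stability and the partition function]\label{thm:finite}
Let $k>3$, and let $(L,\beta)$ be a presentation of $E$.
\begin{enumerate}
\item[(i)] If $E$ is not stable, then $Z_k=\infty$.
\item[(ii)] If $E$ is stable and $(k-1)d_E>d$, then $Z_k<\infty$.
\item[(iii)] For every $L$, the function $[\beta]\mapsto Z_k(L,\beta)$ is
locally integrable on the set of stable classes in $V^*$.
\end{enumerate}
In particular, at each level $k>3$, the bundle is stable if and only if
it has a presentation with finite partition function. For a fixed
presentation and $k>\max\{3,d+1\}$, it is stable if and only if
$Z_k<\infty$.
\end{theorem}

The inequality in (ii) holds at all levels when $d\le2d_E$, and hence for
every maximal subbundle. We expect that it can be dropped. In the
remaining range $3<k\le1+d/d_E$ we prove only the almost everywhere
finiteness given by (iii).

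\begin{theorem}[Large deviations]\label{thm:ldp}
Fix any presentation of a stable bundle $E$. As $k\to\infty$, the laws
$\Pp_k$ satisfy a good LDP on $\mathcal X$ with rate $S-\min S$. The
unique zero $(\phi_*,\gamma_*)$ of the rate is the flat metric on $E$.
\end{theorem}

The existence of the flat metric is an output of the proof. Call a
presentation \emph{flat} if $(\phi_*,\gamma_*)=(0,0)$. Changing the metric
on $L$ and the representative $\beta$ makes any presentation of a stable
bundle flat, and only translates $\Pp_k$; see Section~\ref{sec:clt}. Put
\[
 \Xi(\phi,\gamma)=\begin{pmatrix}\phi&\gamma\\ \gamma^*&-\phi\end{pmatrix}.
\]

\begin{theorem}[Sharp asymptotics and fluctuations]\label{thm:clt}
For any presentation of a stable bundle there is $C\in(0,\infty)$ such that
\[
 Z_k\sim Ck^{-1/2}e^{-k\min S}\qquad(k\to\infty).
\]
For a flat presentation, the finite-dimensional distributions of
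$\sqrt k\,\Xi(\phi,\gamma)$ converge to those of the centered Gaussian
field of traceless Hermitian endomorphisms with squared Cameron--Martin
norm $\frac1\pi\int|\db_E\Xi|^2\dd v$.
\end{theorem}

\subsection{Proof strategy}

Integrating out $c$ shows that $Z_k$ is comparable to
$\E[q_{\theta_b}^{kd}/\det G_{\theta_b}]$. A GMC mass has moments only of
order less than $k-2$, so the exponent $kd$ is always beyond the usual
threshold. Finiteness must come from the minimization in $q_\theta$,
which lets the section vanish where the chaos is large. The argument has
four steps.

\begin{enumerate}
\item \textbf{Moments after an optimal choice of zeros.}
Write $|x-y|$ for the distance on $\Sigma$ divided by the diameter, and set
\begin{equation}\label{eq:Lambda}
 \Lambda_m(\theta)=\inf_{y\in\Sigma^{m-1}}
   \int\prod_{j=1}^{m-1}|x-y_j|^2\,\theta(dx).
\end{equation}
We show that $\Lambda_m(\theta_b)$ has moments of all orders less than
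$m(k-2)$. Stability bounds $q_\theta$ by $\Lambda_{d+d_E}$, and the
determinant supplies the remaining decay. The moment bound is a
probabilistic counterpart of the improved Moser--Trudinger inequality of
Chen--Li \cite{CL}. It must allow concentration points to collide, as
zeros do in Tarantello's blow-up analysis of a related functional
\cite{Tar}.

\item \textbf{Divergence at the critical exponent.}
A destabilizing subbundle determines a divisor of degree $m\le d$. We
place $m$ peaks of the chaos near it and obtain a weighted tail of order
at least $t^{-km}$. A point of multiplicity $j$ is replaced by a small
regular $j$-gon. The estimate has no loss, which is needed for strictly
semistable bundles, where $m=d$.

\item \textbf{The LDP.}
We adjoin the chaos measure to the field by the exponential approximation
and hypercontractivity argument of Fan--Tu \cite{FT1,FT2}. The bound of
Step 1 is uniform in $k$, so Varadhan's lemma applies to the weight. We
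then adjoin $c$ and $\gamma$.

\item \textbf{Expansion at the minimizer.}
As in Laplace's method on Wiener space \cite{BA}, the LDP localizes the
integral near the minimizer. Hypercontractivity controls the remainder
after the second Wiener chaos, and stability makes the second variation
nondegenerate.
\end{enumerate}

\section{Chaos measures, Gram operators, and subbundles}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for the two-sided
bound. Constants may change from line to line.

\subsection{Chaos measures}

We have $\theta_b=e^{2b^2W}\widetilde\theta_b$, where $W$ is smooth and
$\widetilde\theta_b$ is the Wick-ordered chaos, with mean $v$. Let $\nu_b$
be the Wick-ordered chaos, with the same parameter $2b$, of the Dirichlet
GFF on the unit disk $\D$. We use three known facts for $0<b<1$.

First, $\theta_b(B)$ and $\nu_b(B)$ have finite moments of every real
order $p<b^{-2}$, for every relatively compact disk $B$
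\cite{Kah,RV}. Second, Wong's tail theorem \cite[Theorem 1.1]{Wong},
which extends \cite{RVtail}, gives for fixed $a\in(0,1)$
\begin{equation}\label{eq:tail}
 \Pp\{\nu_b(a\D)\ge T\}\asymp T^{-1/b^2},\qquad T\ge1 .
\end{equation}
Third, let $T_r$ be the Gaussian noise operator, which multiplies the
$n$th Wiener chaos by $r^n$. For $b\le b_0<1$ we have
$T_{b/b_0}\widetilde\theta_{b_0}=\widetilde\theta_b$ and
$T_{b/b_0}\nu_{b_0}=\nu_b$. Hypercontractivity \cite[Chapter 5]{Jan} gives
\begin{equation}\label{eq:HC}
 \|T_rF\|_{L^{p'}}\le\|F\|_{L^p}
 \qquad\text{if }1<p\le p'\text{ and }r^2(p'-1)\le p-1 .
\end{equation}
This also holds for Hilbert-valued $F$, because $T_r$ is a Markov
operator. The use of this pair of facts to control chaos moments of order
$b^{-2}$ follows \cite[Lemma 3.2]{FT2}.

\subsection{The zero mode and the smallest eigenvalue}

If $[\beta]=0$, then $w_k$ is proportional to $e^{-2kdc}$ and
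$Z_k=\infty$. From now on we assume $[\beta]\ne0$.

\begin{lemma}[Integration of the zero mode]\label{lem:zero}
We have
\begin{equation}\label{eq:zero}
 Z_k=\frac{\Gamma(kd)}2\Bigl(\frac\pi k\Bigr)^{kd}
 \E\Bigl[e^{b\int X(\sigma_0-2k\sigma)}\,
       \frac{q_{\theta_b}^{kd}}{\det G_{\theta_b}}\Bigr].
\end{equation}
If $Z_k<\infty$, the law of $X$ under $\Pp_k$ has density proportional to
the integrand. The variable $k/(\pi q_\theta)$ is then independent of $X$
and has the Gamma law of shape $kd$. For fixed $k$,
\begin{equation}\label{eq:compare}
 Z_k\asymp\E\bigl[q_{\theta_b}^{kd}/\det G_{\theta_b}\bigr],
\end{equation}
with constants independent of $\beta$. This remains true if $X$ is
normalized to have mean zero on a fixed disk.
\end{lemma}
\begin{proof}
Replacing $\theta_b$ by $e^{2c}\theta_b$ multiplies the determinant by
$e^{2Nc}$, which cancels $\exp(c\int\sigma_0)$. The dependence of $w_k$ on
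$c$ is therefore $\exp(-ke^{-2c}/(\pi q_{\theta_b})-2kdc)$. Taking
$k/(\pi q_\theta)$ as the integration variable proves the first
assertions. By Girsanov's theorem, the exponential factor in
\eqref{eq:zero} shifts $X$ by a bounded function. Both $q_\theta$ and
$\det G_\theta$ are increasing and homogeneous in $\theta$, which gives
\eqref{eq:compare}. A change in the normalization of $X$ is absorbed by
translating $c$.
\end{proof}

\begin{lemma}[The smallest eigenvalue]\label{lem:small}
Let $\lambda_\theta$ be the smallest eigenvalue of $G_\theta$. For all
$a>0$ and $b_0<1$, we have
$\sup_{b\le b_0}\E\lambda_{\theta_b}^{-a}<\infty$.
\end{lemma}
\begin{proof}
Choose $N$ points at which the evaluations on $V$ are independent. There
are disjoint disks $B_j$ around them such that
$\sum_j|\eta(y_j)|^2\gtrsim\|\eta\|_v^2$ whenever $y_j\in B_j$. Averaging
each $y_j$ against $\theta|_{B_j}$ gives
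$\lambda_\theta\gtrsim\min_j\theta(B_j)$. Jensen's inequality for
$T_{b/b_0}$ gives
$\E\widetilde\theta_b(B_j)^{-a}\le\E\widetilde\theta_{b_0}(B_j)^{-a}<\infty$.
\end{proof}

\subsection{Divisors and subbundles}

For an effective divisor $D$, let $V(-D)$ be the space of sections in $V$
that vanish on $D$. The following description of subbundles is classical;
see Lange--Narasimhan \cite{LN}.

\begin{lemma}[Secant criterion]\label{lem:secant}
If $\beta$ vanishes on $V(-D)$, then $\deg D\ge d+d_E$. If $E$ is not
stable, then $\beta$ vanishes on $V(-D)$ for some $D$ with $\deg D\le d$.
\end{lemma}
\begin{proof}
The obstruction to lifting the inclusion $L(-D)\to L$ to $E$ is the image
of $[\beta]$ in $H^1(L^{-2}(D))=V(-D)^*$. If a lift exists, it generates a
subbundle of degree at least $d-\deg D$. Conversely, a subbundle of
nonnegative degree has no nonzero map to $L^{-1}$. It therefore maps
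nontrivially to $L$, and is a lift of some $L(-D)$ with $\deg D\le d$.
\end{proof}

For $x\in\Sigma^n$ put $\Delta(x)=\prod_{i<j}|x_i-x_j|$. Distances are at
most one, so $\Lambda_m$ decreases in $m$.

\begin{lemma}[Deterministic Gram bounds]\label{lem:gram}
Let $E$ be stable, $1\le m\le d+d_E$, and $1\le n\le2d-1$. For all finite
measures $\theta$ of full support,
\begin{equation}\label{eq:gram}
 q_\theta\lesssim\Lambda_m(\theta),\qquad
 \det G_\theta\gtrsim\lambda_\theta^{N-n}\Lambda_n(\theta)^n .
\end{equation}
For $m=d+1$, the first bound is uniform on compact sets of stable classes.
\end{lemma}
\begin{proof}
If $\deg D\le2d-1$, then $H^1(K_\Sigma\otimes L^2(-D))=0$, so restriction
of $V$ to $D$ is surjective. In local coordinates this restriction is
given by divided differences. It thus depends continuously on the points
of $D$, also when they collide, and so does its kernel $V(-D)$.

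Take $D=y_1+\dots+y_{m-1}$, which has degree at most $2d-1$. By
Lemma~\ref{lem:secant} and compactness, the norm of $\beta$ on $V(-D)$ is
bounded below. Hence there is $\eta\in V(-D)$ with $\beta(\eta)=1$ and
$\|\eta\|_v\le C$. The remainder formula for interpolation gives
$|\eta(x)|\lesssim\prod_j|x-y_j|$. Integrating and minimizing over $y$
proves the first bound. The same compactness argument gives its
uniformity.

Let $\mathrm{ev}_x\in V^*$ be evaluation in a unit frame at $x$. Locally
on $\Sigma^n$, the wedge
$\mathrm{ev}_{x_1}\wedge\dots\wedge\mathrm{ev}_{x_n}$ is a product of
Vandermonde factors and a wedge of divided differences. The latter does
not vanish, by surjectivity. The Cauchy--Binet formula therefore gives
\[
 \tr(\wedge^nG_\theta)
 =\frac1{n!}\int|\mathrm{ev}_{x_1}\wedge\dots\wedge\mathrm{ev}_{x_n}|^2
   \dd\theta^{\otimes n}
 \gtrsim\int\Delta^2\dd\theta^{\otimes n}
 \ge\Lambda_n\cdots\Lambda_1\ge\Lambda_n^n ,
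\]
where the variables are integrated one at a time. The left side is
comparable to the product of the $n$ largest eigenvalues of $G_\theta$.
\end{proof}

\section{Moment bounds and finiteness for stable bundles}

\begin{proposition}[Improved moments]\label{prop:moment}
Let $m\ge2$. If $b<1$ and $0<p<b^{-2}$, then
$\E\Lambda_m(\theta_b)^{mp}<\infty$. Moreover, for every $\alpha\in(0,1)$,
\begin{equation}\label{eq:uniform}
 \limsup_{b\downarrow0}
 \bigl\|\Lambda_m(\theta_b)^m\bigr\|_{L^{\alpha/b^2}}<\infty .
\end{equation}
\end{proposition}

We first show that a large value of $\Lambda_m$ forces large masses in $m$
separated balls. We then estimate the joint moments of these masses.

\subsection{Selection of separated balls}

Put $r_i=r_i(x)=\min_{j\ne i}|x_i-x_j|$. Fix $a\le1/12$ so small that
balls of radius $100a$ lie in conformal charts of bounded distortion.

\begin{lemma}[Selection]\label{lem:select}
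For every $\varepsilon>0$ there is $c>0$ with the following property. For
each finite measure $\theta$ of full support, there are distinct points
$x_1,\dots,x_m$ such that
\[
 \theta\bigl(B(x_i,ar_i)\bigr)\prod_{j\ne i}|x_i-x_j|^2
 \ge c\,r_i^\varepsilon\Lambda_m(\theta),\qquad 1\le i\le m .
\]
\end{lemma}
\begin{proof}
Sample $x$ from the probability measure proportional to
$\Delta^2\theta^{\otimes m}$. Given the other points, $x_i$ has law
\[
 \mu(dz)=\frac1U\prod_{j\ne i}|z-x_j|^2\,\theta(dz),
 \qquad\text{where }U\ge\Lambda_m(\theta).
\]
For $n\ge0$, consider the points whose distance to $\{x_j:j\ne i\}$ lies
in $(2^{-n-1},2^{-n}]$. Partition this set into at most $C$ Borel cells of
diameter less than $a2^{-n-1}$. Call such a cell $Q$ light if
$\mu(Q)<\delta2^{-n\varepsilon}$. The conditional probability that $x_i$
lies in a light cell is at most $C\delta\sum_n2^{-n\varepsilon}$. This is
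less than $1/m$ for a suitable $\delta$ independent of $\theta$.

Hence there is an outcome in which no $x_i$ lies in a light cell. The cell
$Q$ of $x_i$ is contained in $B(x_i,ar_i)$, and $|z-x_j|\le2|x_i-x_j|$ on
$Q$. Therefore
\[
 \delta r_i^\varepsilon\Lambda_m\le U\mu(Q)
 \le4^m\,\theta\bigl(B(x_i,ar_i)\bigr)\prod_{j\ne i}|x_i-x_j|^2 .\qedhere
\]
\end{proof}

\subsection{Joint moments of the balls}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
Fix $p_1>1$ and $\alpha<1$, and suppose $p_1\le p\le\alpha b^{-2}$.
Constants may depend on $p_1$ and $\alpha$, but not on $p$ or $b$.

\emph{1. An integral bound.}
Multiply the inequalities of Lemma~\ref{lem:select} to obtain
\[
 \Lambda_m^m\lesssim\Delta(x)^4\prod_ir_i^{-\varepsilon}
     \theta\bigl(B(x_i,ar_i)\bigr).
\]
Now move each $x_i$ to any $x_i'\in B(x_i,ar_i)$. Mutual distances change
by factors in $[1-2a,1+2a]$, and $B(x_i,ar_i)\subset B(x_i',3ar_i(x'))$.
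The set of such $x'$ has volume comparable to $\prod_ir_i^2$. Writing
$B_i=B(x_i,3ar_i)$, we conclude that
\begin{equation}\label{eq:integral}
 \Lambda_m(\theta)^{mp}\le C^p\int_{\Sigma^m}\Delta^{4p}
   \prod_ir_i^{-2-\varepsilon p}\,\theta(B_i)^p\dd v^{\otimes m}.
\end{equation}

\emph{2. Gaussian comparison.}
Fix $x$. Let $Y_i$ be the average of $X$ over $B_i$, plus a common
independent Gaussian variable of variance $C_0$. Then
\[
 \Var Y_i=\log\frac1{r_i}+C_0+O(1),\qquad
 \Cov(Y_i,Y_j)=\log\frac1{|x_i-x_j|}+C_0+O(1).
\]
Let $X_i$ be a Dirichlet GFF on a coordinate disk of radius comparable to
$r_i$, whose concentric half contains $B_i$. Take these fields independent
of each other and of $Y$. For large $C_0$, the field equal to $Y_i+X_i$ on
$B_i$ has covariance at least that of $X$, pointwise on $\bigcup_iB_i$.

All second partial derivatives of $F(u)=\prod_iu_i^p$ are nonnegative.
Along Kahane's Gaussian interpolation \cite{Kah} between the two fields,
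the derivative of $\E F$ of the Wick-ordered masses is a sum of these
derivatives integrated against the difference of covariances. It is thus
nonnegative. Apply this to mollified fields and remove the mollification.
Computing the Gaussian expectation over $Y$, and using $b^2p^2\le p$ for
the bounded terms, gives
\[
 \E\prod_i\theta_b(B_i)^p\le C^p\,\bigl(\E\nu_b(\tfrac12\D)^p\bigr)^m\,
   \Delta^{-4b^2p^2}\prod_ir_i^{2p-2b^2p(p-1)} .
\]
After substitution in \eqref{eq:integral}, the integrand becomes
\[
 \Delta^{4p(1-b^2p)}\prod_ir_i^{2(p-1)(1-b^2p)-\varepsilon p}.
\]
It is at most one if $\varepsilon=2(1-1/p_1)(1-\alpha)$. Hence
\[
 \bigl\|\Lambda_m(\theta_b)^m\bigr\|_{L^p}
 \le C\,\bigl\|\nu_b(\tfrac12\D)\bigr\|_{L^p}^m ,
\]
which proves the first assertion.

\emph{3. Uniformity in $b$.}
Choose $b_0^2<1-\alpha$, so that $1+\alpha/b_0^2<b_0^{-2}$. For $b\le b_0$,
inequality \eqref{eq:HC} gives
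\[
 \bigl\|\nu_b(\tfrac12\D)\bigr\|_{L^{1+\alpha/b^2}}
 \le\bigl\|\nu_{b_0}(\tfrac12\D)\bigr\|_{L^{1+\alpha/b_0^2}}<\infty .
\]
This proves \eqref{eq:uniform}.
\end{proof}

\subsection{Finiteness of the partition function}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(ii) and (iii)]
Take $m=d+d_E$ and $n=\min\{m,2d-1\}$. Since $\Lambda_n\ge\Lambda_m$,
Lemma~\ref{lem:gram} gives
\[
 q_\theta^{kd}/\det G_\theta\lesssim
 \lambda_\theta^{n-N}\Lambda_m(\theta)^{kd-n}.
\]
By \eqref{eq:compare}, H\"older's inequality, Lemma~\ref{lem:small} and
Proposition~\ref{prop:moment}, it suffices to check $kd-n<m(k-2)$. If
$d_E<d$, then $n=m$ and this is the hypothesis $(k-1)d_E>d$. If $d_E=d$,
it reads $(k-2)d>1$, which holds because $k>3$. This proves (ii).

For (iii), note that $1/q_\theta$ is the quadratic form on $V^*$ dual to
$\|\cdot\|_\theta^2$. Hence
$\int_{V^*}e^{-1/q_\theta}\dd[\beta]=\pi^N\det G_\theta$. In polar
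coordinates, this says that the integral of $q_\theta^N$ over the unit
sphere is a constant times $\det G_\theta$. For a compact set
$\mathcal K$ of stable classes, it follows that
\[
 \int_{\mathcal K}\frac{q_\theta^{kd}}{\det G_\theta}\dd[\beta]
 \lesssim\sup_{\mathcal K}q_\theta^{kd-N}.
\]
On $\mathcal K$ we have
$\lambda_\theta\lesssim q_\theta\lesssim\Lambda_{d+1}(\theta)$. Since
$kd-N=(k-2)d+1-g<(k-2)(d+1)$, the right side has finite expectation.
\end{proof}

\section{Divergence for bundles that are not stable}\label{sec:diverge}

In this section $k$ is fixed and $p=b^{-2}=k-2$. Suppose that $\beta$
vanishes on $V(-D)$, where $D=\sum_ij_io_i$ has degree $m\ge1$ and the
points $o_i$ are distinct. Choose small disjoint coordinate disks
$\{|z|\le2\}$ centered at the $o_i$, and trivialize
$K_\Sigma\otimes L^2$ over them. Normalize $X$ to have mean zero on a disk
disjoint from these. Then $X$ has the usual domain Markov property inside
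each chart. In the charts we use Euclidean circle averages, area and
norms, which changes $q_\theta$ and $\det G_\theta$ only by bounded
factors.

\begin{proposition}[Weighted lower bound]\label{prop:lower}
There is $c_0>0$ such that, for all large $t$,
\[
 \E\Bigl[\frac{\one\{q_{\theta_b}\ge c_0t\}}{\det G_{\theta_b}}\Bigr]
 \gtrsim t^{-km}.
\]
\end{proposition}

This implies Theorem~\ref{thm:finite}(i). Indeed, Lemma~\ref{lem:secant}
gives such a divisor with $m\le d$, and \eqref{eq:compare} then yields
$Z_k\gtrsim\int^\infty t^{kd-km-1}\dd t=\infty$.

\subsection{Polygonal configurations}

Let $U_i=\{|z|<1\}$ be the unit disk at $o_i$, and let $U_0$ be the
complement of their union. We suppress the index $i$; every condition
below is imposed in each chart. Fix
$b^2<\kappa<\min\{1,b^2/(1-b^2)\}$, and put
\[
 r=t^{-1/(2j)},\qquad M=r^{2-4j}=t\,r^{2-2j},\qquad \rho=r^{1+\kappa},
 \qquad\zeta=e^{2\pi\ii/j}.
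\]
A configuration $x=(x_0,\dots,x_{j-1})$ is \emph{$\delta$-regular} if
\[
 r<|x_0|<2r,\qquad|x_\ell-\zeta^\ell x_0|\le\delta r\quad(1\le\ell<j).
\]
These configurations have volume comparable to $r^{2j}\delta^{2j-2}$. Fix
$\delta_0\in(0,1)$ so small that the points of a $\delta_0$-regular
configuration have mutual distances comparable to $r$. Write
$B_\ell=B(x_\ell,\rho)$. Set $P_x(z)=\prod_\ell(z-x_\ell)$ on $U$ and
$P_x=1$ on $U_0$. Finally, fix disks $Q_1,\dots,Q_{2j-1}$ with disjoint
closures in $\{4<|z|<5\}$.

Let $K\ge1$. A measure $\mu$, together with numbers
$\delta\in[r^\kappa,\delta_0]$, one for each chart, is \emph{admissible} if
\begin{gather}
 \mu(\Sigma)+\int_U|z|^{-2}\dd\mu\le K,\qquad
 \int_{U_0}|\eta|^2\dd\mu\ge K^{-1}\|\eta\|_v^2\quad(\eta\in V),
 \label{eq:A1}\\
 \int_{4r<|z|<1}(r/|z|)^4\dd\mu\le K\delta^2r^2,\qquad
 \mu(rQ_n)\ge K^{-1}\delta^2r^2\quad(1\le n\le2j-1).\label{eq:A2}
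\end{gather}
A point $y$ with $|y|<3r$ is \emph{good} if
\begin{equation}\label{eq:A3}
 \int_{|z|\le4r}|z-y|^{-2}\dd\mu\le K\delta^2,\qquad
 \int_{|z|\le4r,\ |z-y|\ge\rho}|z-y|^{-4}\dd\mu\le r^{-2}.
\end{equation}

\begin{lemma}[Gram operator of a polygon]\label{lem:polygon}
Let $t$ be large, let $(\mu,\delta)$ be admissible, and let $x$ be a
$\delta$-regular configuration of good points. Suppose that
$\theta(B_\ell)\asymp M$ for all $\ell$, and that
$\theta\asymp|P_x|^{-4}\mu$ outside the disks $B_\ell$. Then
\[
 q_\theta\gtrsim t,\qquad
 \det G_\theta\lesssim\prod_it^{2j-1}\delta^{2j-2},\qquad
 \theta\{|z|\le4r\}\lesssim M .
\]
The constants depend on $K$ and on the constants in the hypotheses, but
not on $t$, $\delta$, $x$ or $\mu$.
\end{lemma}
\begin{proof}
Write $[\eta]=\sup_{|z|\le5r}|\eta|$, so that $|\eta'|\le[\eta]/r$ on
$\{|z|\le4r\}$.

\emph{1. Upper bound for the norm.} We claim that
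\begin{equation}\label{eq:upperform}
 \|\eta\|_\theta^2\lesssim\|\eta\|_v^2
 +\sum_i\Bigl(M\sum_\ell|\eta(x_\ell)|^2+M\delta^2[\eta]^2\Bigr).
\end{equation}
If $|z|\le4r$ and $x_\ell$ is the point nearest to $z$, then
\[
 |\eta(z)|^2\le2|\eta(x_\ell)|^2+2|z-x_\ell|^2r^{-2}[\eta]^2,\qquad
 |P_x(z)|^{-4}\lesssim r^{4-4j}|z-x_\ell|^{-4}.
\]
On $B_\ell$ use $\rho/r\le\delta$, and outside the disks use
\eqref{eq:A3}. This bounds the contribution of $\{|z|\le4r\}$. Applied to
the constant function $1$, it also bounds the mass of that set. For
$4r<|z|<1$, we have $|P_x|\asymp|z|^j$, and Taylor's formula gives
\[
 |\eta(z)|\lesssim(|z|/r)^{2j-2}[\eta]+|z|^{2j-1}\|\eta\|_v .
\]
The upper bounds in \eqref{eq:A1} and \eqref{eq:A2} now prove
\eqref{eq:upperform}.

\emph{2. The determinant.}
Let $A_0,\dots,A_{2j-2}$ be the successive divided differences at the
$2j-1$ nodes $x_0,\dots,x_{j-1},0,\dots,0$. They are uniformly bounded
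functionals on $V$. Newton's formula gives
\[
 |\eta(x_\ell)|\lesssim\sum_{n<j}r^n|A_n\eta|,\qquad
 [\eta]\lesssim\sum_{n\le2j-2}r^n|A_n\eta|+r^{2j-1}\|\eta\|_v .
\]
Since $Mr^{4j-2}=1$, estimate \eqref{eq:upperform} implies
$G_\theta\lesssim I+\sum_i\sum_nc_nA_n^*A_n$. Here $c_n=Mr^{2n}$ for
$n<j$, and $c_n=M\delta^2r^{2n}$ for $j\le n\le2j-2$. Each $c_n$ is at
least one, because $\delta\ge r$. Adding the rank one terms one at a time
gives
\[
 \det G_\theta\lesssim\prod_i\prod_nc_n
 =\prod_i(Mr^{2j-2})^{2j-1}\delta^{2j-2}=\prod_it^{2j-1}\delta^{2j-2}.
\]

\emph{3. The extension class.}
By \eqref{eq:A1}, $\|\eta\|_v\lesssim\|\eta\|_\theta$. Interpolation at
arbitrary points $z_n\in rQ_n$ gives
$[\eta]\lesssim\sum_n|\eta(z_n)|+r^{2j-1}\|\eta\|_v$. By \eqref{eq:A2},
$\theta(rQ_n)\gtrsim M\delta^2$. Averaging over the $z_n$ therefore yields
$M\delta^2[\eta]^2\lesssim\|\eta\|_\theta^2$. For $z\in B_\ell$ we have
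$|\eta(\zeta^\ell x_0)|\le|\eta(z)|+2\delta[\eta]$. Averaging over
$B_\ell$ gives
\begin{equation}\label{eq:vertices}
 M|\eta(\zeta^\ell x_0)|^2\lesssim\|\eta\|_\theta^2 .
\end{equation}
Since $\beta(\eta)$ depends only on the restriction of $\eta$ to $D$, there
are fixed polynomials $u=u_i$ with
\[
 \beta(\eta)=\sum_i\oint_{|z|=1}\frac{u(z)\eta(z)}{z^j}\dd z .
\]
Replace $z^j$ by $z^j-x_0^j$. The error is $O(r^j\|\eta\|_v)$, and the
residue theorem gives
\[
 |\beta(\eta)|\lesssim t^{-1/2}\|\eta\|_v
   +\sum_ir^{1-j}\sum_\ell|\eta(\zeta^\ell x_0)| .
\]
With \eqref{eq:vertices} and $tr^{2-2j}=M$, this proves
$t|\beta(\eta)|^2\lesssim\|\eta\|_\theta^2$, that is, $q_\theta\gtrsim t$.
\end{proof}

\subsection{Insertion of peaks}

Call a function $f\ge0$ on $\D$ \emph{$K$-tame} if $K^{-1}\le f\le K$ on
$\frac34\D$ and $\int_\D f\le K$.

\begin{lemma}[A peak of prescribed mass]\label{lem:peak}
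For every $K$ there are $c,C>0$ such that, for every $K$-tame $f$ and
every $T\ge1/K$,
\[
 \Pp\Bigl\{T\le\int f\dd\nu_b\le CT\Bigr\}\ge cT^{-p}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:tail}, the event
$\mathcal B=\{\nu_b(\frac12\D)\ge KT,\ \nu_b(\frac34\D)\le C_1T\}$ has
probability at least $cT^{-p}$ if $C_1$ is large. For $|w|\ge3/4$, the
Green function with pole $w$ is uniformly bounded on $\frac12\D$.
Girsanov's theorem and \eqref{eq:tail} give
\[
 \E\Bigl[\one_{\mathcal B}\int_{|w|\ge3/4}f\dd\nu_b\Bigr]
 \le K\,\Pp\{C\nu_b(\tfrac12\D)\ge KT\}\lesssim T^{-p}.
\]
Given $\mathcal B$, the integral over $|w|\ge3/4$ is thus bounded by a
constant with probability at least $1/2$. On $\mathcal B$, the integral
over $\frac34\D$ lies in $[T,KC_1T]$.
\end{proof}

For a disk $B(y,u)$ in a chart, let $\mathfrak h$ be the harmonic extension
of $X$ into the disk. Define
\[
 \mathsf m(y,u)=u^{2+2b^2}e^{2bX_u(y)},\qquad
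 f_{y,u}(w)=(1-|w|^2)^{2b^2}e^{2b(\mathfrak h(y+uw)-\mathfrak h(y))}.
\]
The Markov property and scaling give
\begin{equation}\label{eq:markov}
 \theta_b\bigl(B(y,u)\bigr)=\mathsf m(y,u)\int f_{y,u}\dd\nu_b ,
\end{equation}
where this copy of $\nu_b$ is independent of the field outside the disk.
Take $\mu=\theta_b$, and define $\delta$ by $\delta^2r^2=\mathsf m(0,r)$.
Call $y$ \emph{very good} if it is good, $f_{y,\rho}$ is $K$-tame, and
$\mathsf m(y,\rho)\le\rho^4r^{-2}$. The next lemma is proved in
Appendix~\ref{app:regular}.

\begin{lemma}[Typical regularity]\label{lem:typical}
For every $\varepsilon>0$ there is $K$ such that, for all large $t$, the
following event $\mathcal G$ has probability at least $1/2$: the pair
$(\theta_b,\delta)$ is admissible, and in each chart the points of
$\{|y|<3r\}$ that are not very good have area at most $\varepsilon r^2$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
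Fix $K$ from Lemma~\ref{lem:typical} with $\varepsilon=1/m$. Let $F$ be
the random variable in the proposition. For a $\delta_0$-regular $x$, let
$\mathcal A_x$ be the event that $\theta_b(B_\ell)\ge M$ for all $\ell$ and
$\theta_b\{|z|\le4r\}\le C_0M$. The constants $c_0,C_0$ are those supplied
by Lemma~\ref{lem:polygon} in Step 2 below.

\emph{1. A change of measure.}
Fix $x$, and condition on the field outside the $m$ disks $B_\ell$. The
copies of $\nu_b$ in \eqref{eq:markov} are then independent. Put
\[
 J_x=\prod_i\prod_\ell\bigl(\mathsf m(x_\ell,\rho)/M\bigr)^p .
\]
The variance of $\sum_{i,\ell}X_\rho(x_\ell)$ is
$\sum_i(j\log\frac1\rho+j(j-1)\log\frac1r)+O(1)$. Since $2bp=2/b$,
\begin{equation}\label{eq:EJ}
 \E J_x\asymp\prod_i\rho^{2j}(Mr^{2j-2})^{-pj}=t^{-pm}\prod_i\rho^{2j}.
\end{equation}
Weighting by $J_x$ shifts the field by a deterministic function $\psi_x$.
It is bounded on $U_0$, and on $U$ it satisfies
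\[
 e^{2b\psi_x(z)}\asymp\prod_\ell\max\{|z-x_\ell|,\rho\}^{-4}.
\]
Outside the disks, the shift multiplies the chaos by a function comparable
to $|P_x|^{-4}$. It changes $f_{x_\ell,\rho}$ by a bounded factor, and it
multiplies $\mathsf m(x_\ell,\rho)$ by a number comparable to
$\rho^{-4}r^{4-4j}$.

\emph{2. The contribution of one configuration.}
Let $\mathcal G_x$ be the event, for the unshifted field, that $\mathcal G$
holds and $x$ is a $\delta$-regular configuration of very good points. On
$\mathcal G_x$, the shifted functions $f_{x_\ell,\rho}$ are $CK$-tame, and
the shifted values of $\mathsf m(x_\ell,\rho)$ are at most $CM$. Resample
the copies of $\nu_b$, and apply Lemma~\ref{lem:peak} with
$T=M/\mathsf m(x_\ell,\rho)$. With conditional probability at least a
constant times the shifted value of $J_x$, every disk $B_\ell$ receives
mass in $[M,CM]$. Lemma~\ref{lem:polygon} then applies, with $\mu$ the
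unshifted chaos. Together with \eqref{eq:EJ}, this gives
\begin{equation}\label{eq:onex}
 \E[F\one_{\mathcal A_x}]\gtrsim t^{-pm}\,
 \E\Bigl[\one_{\mathcal G_x}\prod_i\rho^{2j}\,t^{1-2j}\delta^{2-2j}\Bigr].
\end{equation}

\emph{3. Integration over configurations.}
Under the uniform law on $\delta$-regular configurations, each $x_\ell$ has
density at most $1/(3\pi r^2)$, whatever the value of $\delta$. On
$\mathcal G$, at least half of these configurations therefore consist of
very good points. Since $r^{2j}=1/t$,
\[
 \int\one_{\mathcal G_x}\dd x\gtrsim
 \one_{\mathcal G}\prod_it^{-1}\delta^{2j-2}.
\]
On the other hand, Fubini's theorem gives
$\int_{|y|<3r}\theta_b(B(y,\rho))\dd y\le\pi\rho^2\theta_b\{|z|\le4r\}$.
Hence $\int\one_{\mathcal A_x}\dd x\lesssim\prod_i\rho^{2j}$ for every
outcome. Now integrate \eqref{eq:onex} over $x$. The powers of $\rho$ and
$\delta$ cancel, and we obtain
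\[
 \E F\gtrsim t^{-pm}\prod_it^{-2j}=t^{-(p+2)m}=t^{-km}.\qedhere
\]
\end{proof}

\section{Large deviations for the random metric}

We return to the mean zero field $X$ and assume that $E$ is stable. Finite
positive measures carry the weak topology, which agrees on them with the
topology of $H^{-2}(\Sigma)$. Note that $kb^2\to1$.

\subsection{The joint LDP for the field and its chaos}

The next lemma is the closed surface version of the joint LDPs in
\cite{FT1} and \cite[Proposition 3.3]{FT2}. We include the short proof.

\begin{lemma}[Enhanced Gaussian LDP]\label{lem:enhanced}
Under $\Pp$, the pair $(bX,\theta_b)$ satisfies a good LDP in
$H^{-s}\times H^{-2}$. Its rate at $(u,\theta)$ is $\Dir(u)$ if $u\in H^1$
has mean zero and $\theta=e^{2u}v$, and is infinite otherwise.
\end{lemma}
\begin{proof}
Let $P_n$ project onto the first $n$ Laplace eigenfunctions, and put
\[
 \widetilde\theta_{b,n}=\E[\widetilde\theta_b\mid P_nX]
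 =e^{2bP_nX-2b^2\Var P_nX}v .
\]
The variable $\widetilde\theta_{1/2}$ belongs to $L^2(\Pp;H^{-2})$, and
conditioning on $P_nX$ commutes with $T_r$. For $b\le1/2$, inequality
\eqref{eq:HC} and martingale convergence give
\[
 \|\widetilde\theta_b-\widetilde\theta_{b,n}\|_{L^{1+1/(4b^2)}(H^{-2})}
 \le\|\widetilde\theta_{1/2}-\widetilde\theta_{1/2,n}\|_{L^2(H^{-2})}
 \longrightarrow0 .
\]
By Markov's inequality, the $\widetilde\theta_{b,n}$ are exponentially good
approximations of $\widetilde\theta_b$. For fixed $n$, the factors
$e^{-2b^2\Var P_nX}$ and $e^{2b^2W}$ tend uniformly to one and do not
affect the LDP. Finally,
\[
 \|e^{2P_nu}-e^{2u}\|_{L^1}\le
 2\|P_nu-u\|_{L^2}\|e^{2P_nu}+e^{2u}\|_{L^2}\longrightarrow0
\]
uniformly on bounded subsets of $H^1$, by the Moser--Trudinger inequality.
The Gaussian LDP for $bX$ and the extended contraction principle
\cite[Theorem 4.2.23]{DZ} complete the proof.
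\end{proof}

\subsection{Weighting and identification of the rate}

\begin{proof}[Proof of Theorem~\ref{thm:ldp}]
\emph{1. The weight.}
Restrict Lemma~\ref{lem:enhanced} to the relatively open set of positive
measures with $G_\theta$ invertible. This set has full probability and
contains every point of finite rate. By Lemma~\ref{lem:zero}, the law of
$(bX,\theta_b)$ under $\Pp_k$ has density proportional to $Re^{k\Phi}$,
where
\[
 \Phi(u,\theta)=d\log q_\theta-2\int u\,\sigma,\qquad
 R(u,\theta)=\frac{e^{\int u\,\sigma_0}}{\det G_\theta}.
\]
Both functions are continuous. Choose $a>1$ with $a^2d<d+1$. For some
$\alpha<1$ and all large $k$, we have $a^2kd\le\alpha(d+1)b^{-2}$. Thus
\eqref{eq:gram} and \eqref{eq:uniform} give
$\E q_{\theta_b}^{a^2kd}\le C^k$. By H\"older's inequality and
Lemma~\ref{lem:small},
\begin{equation}\label{eq:varadhan}
 \E\bigl[(Re^{k\Phi})^a\bigr]\le C^k .
\end{equation}

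Regard $\Phi+k^{-1}\log R$ as a continuous function of $(u,\theta,k^{-1})$.
The lower bound in Varadhan's lemma, applied to \eqref{eq:varadhan}, shows
that $a\Phi-\Dir$ is bounded above on the set of finite rate. Therefore
\[
 \Dir-\Phi\ge(1-1/a)\Dir-C,
\]
and $\Dir-\Phi$ has compact sublevel sets. Estimate \eqref{eq:varadhan} is
also the moment condition for Varadhan's lemma, even after a bounded
continuous function is added to $\Phi$. By
\cite[Theorems 4.3.1 and 4.4.13]{DZ}, the weighted laws satisfy a good LDP
with rate $\Dir-\Phi-\min(\Dir-\Phi)$.

\emph{2. The zero mode.}
The independent variable $y=1/(\pi q_\theta)$ of Lemma~\ref{lem:zero} has
good rate $y-d-d\log(y/d)$ on $(0,\infty)$. Moreover,
$c=-\frac12\log(\pi yq_{\theta_b})$. By contraction, $(\phi,\theta)$ has
good rate $S_0-\min S_0$, where
\[
 S_0(\phi)=\Dir(\phi)+2\int\phi\,\sigma+\frac1{\pi q_\theta}
 \qquad\text{if }\phi\in H^1\text{ and }\theta=e^{2\phi}v,
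\]
and the rate is infinite otherwise.

\emph{3. Finitely many coordinates of $\omega$.}
Choose finite-dimensional spaces $V\subset V_1\subset V_2\subset\cdots$ of
smooth forms, with union dense in $C^\infty$. By \eqref{eq:omega}, the
restriction $\omega|_{V_n}$ can be realized as a continuous function of
$\theta$ and $k^{-1/2}\xi$, where $\xi$ is an independent standard complex
Gaussian vector. It equals $\beta$ on $V$, where its squared dual
$\theta$-norm is $1/q_\theta$. Its cost on the $\theta$-orthogonal
complement of $V$ is $1/\pi$ times its squared dual norm there. By
contraction and Pythagoras' theorem, $(\phi,\omega|_{V_n})$ has rate
\[
 \Dir(\phi)+2\int\phi\,\sigma
 +\frac1\pi\sup_{0\ne\tau\in V_n}
   \frac{|\omega(\tau)|^2}{\int|\tau|^2e^{2\phi}\dd v}-\min S_0 .
\]
By the Riesz representation theorem, these rates increase to
$S(\phi,\gamma)-\min S_0$. The same theorem gives $S_0=\min_\gamma S$.

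\emph{4. Exponential tightness.}
Fix $A>0$, and apply Step 2 with $s/2$ in place of $s$. Outside an event of
probability at most $e^{-Ak}$, the quantities $\|\phi\|_{H^{-s/2}}$,
$\theta(\Sigma)$ and $\lambda_\theta^{-1}$ are bounded in terms of $A$.
The conditional mean of $\omega$ is then a measure of bounded mass. Dirac
masses are bounded in $H^{-1-s/2}$. In that space the conditional mean is
therefore bounded, and the conditional covariance has trace $O(1/k)$.
Gaussian tail bounds and ellipticity of $\db$ now bound $\gamma$ in
$H^{-s/2}$, outside a further event of probability at most $e^{-Ak}$. Thus
the laws $\Pp_k$ are exponentially tight in $\mathcal X$.

Every sequence of levels consequently has a subsequence with a good LDP
\cite[Lemma 4.1.23]{DZ}. The map
$(\phi,\gamma)\mapsto(\phi,(\omega|_{V_n})_n)$ is continuous and injective.
Step 3 and the Dawson--G\"artner theorem \cite[Theorem 4.6.1]{DZ} identify
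every subsequential rate as $S-\min S$. This proves the LDP.

\emph{5. The minimizer.}
A good rate attains its minimum. At a minimizer, variation in $\gamma$
shows that $e^{-2\phi}\omega$ is the metric dual of some $\eta\in V$.
Variation in $\phi$ gives
\begin{equation}\label{eq:flat}
 \sigma-\frac{\ii}{2\pi}\partial\db\phi=\frac1\pi e^{2\phi}|\eta|^2v .
\end{equation}
The right side lies in $L^p$ for every finite $p$, so $\phi$ and $\gamma$
are smooth by elliptic regularity. Consider the Chern connection of
$|\cdot|_{\phi,\gamma}$, written in the orthogonal splitting determined by
$L^{-1}$. Holomorphicity of $\eta$ says that the off-diagonal part of its
curvature vanishes, and \eqref{eq:flat} says that the diagonal part
vanishes. So the metric is flat. A stable bundle has at most one flat
metric with a given determinant \cite{Don83}.
\end{proof}

\section{The Gaussian fluctuations}\label{sec:clt}

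\begin{proof}[Proof of Theorem~\ref{thm:clt}]
\emph{1. Reduction to a flat presentation.}
Multiply the squared norm on $L$ by $e^{\phi_*}$, and replace $\beta$ by
$\db\gamma_*+\beta$. The new presentation is flat, with curvature form
$\sigma'=\sigma-\frac\ii{2\pi}\partial\db\phi_*$. The substitution
$\phi=\phi_*+\phi'$ produces the Cameron--Martin factor
\[
 \exp\Bigl(-(k-2)\Dir(\phi_*)-2(k-2)\int\phi'(\sigma'-\sigma)\Bigr).
\]
The coefficient of $\int\phi\,\sigma$ in \eqref{eq:weight} is also
$-2(k-2)$. Hence the new normalized measure is the law of
$(\phi-\phi_*,\gamma-\gamma_*)$. Integrating \eqref{eq:flat} shows that the
last term of \eqref{eq:action} equals $d$ at the minimizer. The old
partition function is therefore $Ce^{-k(\min S-d)}$ times the new one,
with $C$ independent of $k$.

We may thus assume that the presentation is flat. Then $\min S=d$, and
there is $\eta_*\in V$ with
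\[
 \beta(\tau)=\langle\tau,\eta_*\rangle_v,\qquad
 |\eta_*|^2v=\pi\sigma,\qquad
 1/q_\theta=\langle G_\theta^{-1}\eta_*,\eta_*\rangle_v .
\]
Write $\Pi=\Pi_v$, and let $\|\cdot\|$ denote the $H^{-2}$ norm.

\emph{2. Expansion of the chaos.}
Put $c=b\xi$ and $\Psi=\xi+X$, and give $\xi$ an independent standard
Gaussian law. Then $\phi=b\Psi$ and
$Z_k=b\sqrt{2\pi}\,\E[e^{\xi^2/2}w_k]$. Write
\[
 \theta-v=bH_1+b^2H_2+R_b,\qquad
 H_1=2\Psi,\qquad H_2=2(\,{:}\Psi^2{:}+W+1).
\]
The measure $\theta$ is $e^{2b^2(W+1)}$ times the Wick exponential of
$2b\Psi$. The latter equals $\sum_l(2b)^lJ_l$, where $J_l$ lies in the
$l$th chaos and $\sup_l\|J_l\|_{L^2(H^{-2})}<\infty$. By \eqref{eq:HC},
$\|J_l\|_{L^n(H^{-2})}\le Cn^{l/2}$. Consequently $\|H_1\|^2$ and $\|H_2\|$
have small exponential moments, and
\[
 \|R_b\|_{L^n(H^{-2})}\le Cb^3n^{3/2},\qquad1\le n\le(4b)^{-2}.
\]
For $\delta\le1$, let $Y=b^{-2}\|R_b\|\one\{\|R_b\|\le\delta\}$. In this
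range of $n$,
\begin{equation}\label{eq:Y}
 \|Y\|_{L^n}\le(Cbn^{3/2})^{2/3}(\delta b^{-2})^{1/3}\le C\delta^{1/3}n .
\end{equation}
For larger $n$ the same bound follows from $Y\le\delta b^{-2}\le16\delta n$.
Hence any given exponential moment of $Y$ is bounded uniformly in $b$,
provided $\delta$ is small.

\emph{3. Expansion of the weight.}
Let $\mathcal N_\delta=\{\|bH_1\|+\|b^2H_2\|+\|R_b\|\le\delta\}$. On this
event $A=G_\theta-I$ has norm $O(\delta)$, and for small $\delta$
\[
 \frac1{\pi q_\theta}=d-\frac1\pi\int|\eta_*|^2\dd(\theta-v)
   +\frac1\pi\|A\eta_*\|_v^2+O(|A|^3).
\]
In \eqref{eq:weight}, the term linear in $H_1$ cancels
$-2k\int\phi\,\sigma$. Define
\[
 \mathcal V=\int H_2\,\sigma-\frac4\pi\|\Pi(\Psi\eta_*)\|_v^2 .
\]
For $b^2\le\delta$, we obtain on $\mathcal N_\delta$
\begin{equation}\label{eq:error}
 |\log w_k+kd-\mathcal V|
 \le C\delta\bigl(1+\|H_1\|^2+\|H_2\|\bigr)+Cb^{-2}\|R_b\| .
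\end{equation}
Taking $\delta=\sqrt b$ shows that $e^{kd}w_k\to e^{\mathcal V}$ in
probability.

The variable $\xi^2/2+\mathcal V$ is a constant plus an element of the
second chaos. Subtracting its quadratic form from half the squared
Cameron--Martin norm of $\Psi$ leaves
\begin{equation}\label{eq:Q}
 \mathcal Q(\psi)=\Dir(\psi)-2\int\psi^2\sigma
    +\frac4\pi\|\Pi(\psi\eta_*)\|_v^2,\qquad\psi\in H^1 .
\end{equation}
By Lemma~\ref{lem:hessian}, $\mathcal Q$ is positive definite. The
quadratic form of a second chaos variable is compact, so its eigenvalues
are bounded above by a number less than $1/2$. It follows that
$e^{\xi^2/2+\mathcal V}\in L^{1+\varepsilon}$ for some $\varepsilon>0$. By
\eqref{eq:Y}, \eqref{eq:error} and H\"older's inequality, the variables
$e^{\xi^2/2+kd}w_k\one_{\mathcal N_\delta}$ are uniformly integrable for a
small $\delta$, which we now fix.

\emph{4. Localization.}
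Let $\mathcal N'=\{\|bH_1\|\le\delta',\ \|\theta-v\|\le\delta'\}$, where
$\delta'\le\delta/6$. The LDP for $(\phi,\theta)$ gives
$\Pp_k(\mathcal N')\to1$. On $\mathcal N'$ we have
$e^{\xi^2/2+kd}w_k\le e^{Ck\delta'}$. On
$\mathcal N'\setminus\mathcal N_\delta$ we have $\|b^2H_2\|\ge\delta/4$,
which has Gaussian probability at most $Ce^{-c\delta k}$. This set
therefore contributes $o(1)$ if $\delta'$ is small. We conclude that
\[
 e^{\xi^2/2+kd}w_k\longrightarrow e^{\xi^2/2+\mathcal V}\quad\text{in }L^1,
 \qquad
 Z_k\sim\sqrt{2\pi/k}\;e^{-kd}\,\E\,e^{\xi^2/2+\mathcal V}.
\]
Moreover, the law of $\Psi$ under $\Pp_k$ converges in total variation to
the centered Gaussian law with squared Cameron--Martin norm $2\mathcal Q$.

\emph{5. The field $\gamma$.}
Let $\tau$ be smooth with $\Pi\tau=0$. By \eqref{eq:omega}, the conditional
mean of $\sqrt k\,\db\gamma(\tau)$ is
\[
 \sqrt k\,\bigl\langle G_\theta^{-1}\Pi\bigl(\tau(\theta-v)\bigr),
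   \eta_*\bigr\rangle_v=2\beta(\Psi\tau)+o(1),
\]
and its conditional variance is $\pi\|\tau\|_v^2+o(1)$. The errors tend to
zero in probability. Given $\Psi$, the limit of $\sqrt k\,\db\gamma$ is
thus the projection onto the range of $\db$ of $2\Psi\beta$ plus a complex
white noise of intensity $\pi$. The joint limit is centered Gaussian. Its
squared Cameron--Martin norm is twice the right side of
\eqref{eq:hessian}, which is $\frac1\pi\int|\db_E\Xi|^2\dd v$.
\end{proof}

\appendix

\section{Local regularity of the chaos}\label{app:regular}

We use the notation of Section~\ref{sec:diverge}. Tightness below is
uniform in $t$ and in the center of the disk.

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
For the harmonic extension into $B(y,u)$, we have
\[
 \Var\bigl(\mathfrak h(y+uw)-\mathfrak h(y)\bigr)=-\log(1-|w|^2)+O(1).
\]
Thus $\E f_{y,u}(w)\le C$. By the mean value property, the supremum of
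$|\log f_{y,u}|$ over $\frac34\D$ is tight. Hence $f_{y,u}$ is $K$-tame with
probability tending to one as $K\to\infty$. By \eqref{eq:markov}, the ratio
$\theta_b(B(y,u))/\mathsf m(y,u)$ has bounded mean, and its logarithm is
tight.

For $|y|\le5r$ and $u\le1$, the variance of $X_u(y)-X_r(0)$ is at most
$|\log(u/r)|+C$. Apply Markov's inequality and a Gaussian tail bound, and
sum over dyadic radii. For every $\epsilon>0$, with probability tending to
one as $K'\to\infty$, we obtain
\begin{equation}\label{eq:growth}
 \theta_b\bigl(B(y,u)\bigr)\le
 K'\delta^2r^2(u/r)^{2+2b^2}\max\{u/r,r/u\}^{\epsilon}
 \qquad\text{for all }u\le1 .
\end{equation}
Choose $\epsilon$ so small that $2<2+2b^2\pm\epsilon<4$. Summing over dyadic
annuli gives the first bounds in \eqref{eq:A2} and \eqref{eq:A3}. The same
argument with $r=1$ and $y=0$ gives the first bound in \eqref{eq:A1}. The
second bound in \eqref{eq:A1} holds with high probability because the
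chaos has full support. The second bound in \eqref{eq:A2} follows from the
tightness in the first paragraph and the variance estimate.

In probability, $\delta=r^{b^2+o(1)}$ and
$\mathsf m(y,\rho)=\rho^{2+2b^2+o(1)}$. Since $\kappa>b^2$, we have
$r^\kappa\le\delta\le\delta_0$ with probability tending to one. Since
$\kappa(1-b^2)<b^2$, the same holds for $\mathsf m(y,\rho)\le\rho^4r^{-2}$.
By \eqref{eq:growth}, the second integral in \eqref{eq:A3} is at most
\[
 CK'r^{-2}\,\delta^2\,r^{-\kappa(2-2b^2+\epsilon)},
\]
which is $o(r^{-2})$ in probability if $\epsilon$ is small enough.

Thus, for large $K$ and then large $t$, admissibility fails with
arbitrarily small probability. The same is true of the property of being
very good, uniformly in the point $y$. Fubini's theorem and Markov's
inequality complete the proof.
\end{proof}

\section{The second variation}

The following identity is the second variation of Donaldson's functional
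\cite{Don85} in our coordinates.

\begin{lemma}[Nondegeneracy]\label{lem:hessian}
Fix a flat presentation of a stable bundle. Let $P$ be the orthogonal
projection of $L^{-2}$-valued $(0,1)$-forms onto the range of $\db$. For
$\psi,\gamma\in H^1$ and $\Xi=\Xi(\psi,\gamma)$,
\begin{equation}\label{eq:hessian}
 \frac1{2\pi}\int|\db_E\Xi|^2\dd v
 =\mathcal Q(\psi)+\frac1\pi\int|\db\gamma-2P(\psi\beta)|^2\dd v .
\end{equation}
In particular, $\mathcal Q(\psi)>0$ for $\psi\ne0$.
\end{lemma}
\begin{proof}
By density we may take smooth fields. Direct computation gives
\[
 \db_E\Xi=\begin{pmatrix}
 \db\psi+\beta\gamma^*&\db\gamma-2\psi\beta\\
 \db\gamma^*&-\db\psi-\beta\gamma^*\end{pmatrix}.
\]
The bundle $L^{-2}$ has curvature form $-2\sigma=-\frac2\pi|\beta|^2v$, and
$\db^*\beta=0$. Integration by parts therefore gives
\begin{gather*}
 \int|\db\gamma^*|^2\dd v
   =\int\bigl(|\db\gamma|^2-2|\beta|^2|\gamma|^2\bigr)\dd v,\\
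 \Rea\int\langle\db\psi,\beta\gamma^*\rangle\dd v
   =-\Rea\int\psi\langle\db\gamma,\beta\rangle\dd v .
\end{gather*}
Substituting these identities, we find
\[
 \frac12\int|\db_E\Xi|^2\dd v
 =\int\bigl(|\db\psi|^2+|\db\gamma-2\psi\beta|^2-2\psi^2|\beta|^2\bigr)\dd v .
\]
Now $\int|\db\psi|^2\dd v=\pi\Dir(\psi)$. The orthogonal complement of the
range of $\db$ is the metric dual of $V$, so $(1-P)(\psi\beta)$ has norm
$\|\Pi(\psi\eta_*)\|_v$. Comparison with \eqref{eq:Q} proves
\eqref{eq:hessian}.

Finally, choose $\gamma$ with $\db\gamma=2P(\psi\beta)$. Then
$\mathcal Q(\psi)\ge0$, with equality only if $\Xi$ is holomorphic. A
holomorphic endomorphism of a stable bundle is scalar. Since $\Xi$ is
traceless, equality forces $\psi=0$.
\end{proof}

\end{document}
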